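# Moderate measures and Hölder continuous solutions to the Monge-Ampère equations on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that a probability measure on a compact Kähler manifold is the Monge-Ampère measure of a Hölder continuous $\omega$-psh function if and only if it is moderate. This is the full converse to the theorem of Dinh, Nguyên and Sibony. We also determine, up to the endpoint, the best Hölder exponent in Hiep's partial converse.

## 1. Introduction

Let $(X,\omega)$ be a connected compact Kähler manifold of dimension $n$ with $\int_X\omega^n=1$. Write $\omega_\varphi=\omega+dd^c\varphi$, and let $\mathrm{PSH}(X,\omega)$ be the set of $\omega$-psh functions. We ask for which probability measures $\mu$ the equation $\omega_u^n=\mu$ has a Hölder continuous solution. The smooth case is due to Yau [Yau], and the case of densities in $L^p(\omega^n)$, $p>1$, to Kołodziej [Ko3]. Dinh, Nguyên and Sibony [DNS] showed that $\mu$ must be moderate. Hiep [H] proved a partial converse: a Hölder continuous solution exists for $f\mu$ when $f\in L^p(\mu)$, $p>1$, and
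$$\mu(B(x,r))\le Ar^{2n-2+\alpha}\quad\text{for all balls }B(x,r)\subset X.\tag{1.1}$$

The full converse was posed as a problem in [DDGHKZ] and in [DN], where a negative answer was expected. It was known for $n=1$ and for measures with isolated radial or toric singularities [DDGHKZ]. Measures on generic real submanifolds were treated in [Vu]. The known characterizations use local subsolutions [DDGHKZ], super-potentials [DN] or the complex Sobolev space [DKN]. Our main result answers the problem positively.

**Theorem A.** *For a probability measure $\mu$ on $X$ the following are equivalent.*

*(i) $\mu=\omega_u^n$ for a Hölder continuous $\omega$-psh function $u$.*

*(ii) $\mu$ is moderate.*

*(iii) For each $\varphi\in\mathrm{PSH}(X,\omega)$ there is $\epsilon>0$ with $e^{-\epsilon\varphi}\in L^1(\mu)$.*

*(iv) There are $\alpha,A>0$ such that $\mu(K)\le A\exp(-\alpha\,C_X(K)^{-1/n})$ for all Borel sets $K$, where $C_X$ is the Monge-Ampère capacity.*

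*(v) Each point has a neighbourhood $U$ and constants $\gamma,A>0$ such that*
$$\mu\big(\phi(\overline{\mathbb D}_{1/2}^{\,n-1}\times\overline{\mathbb D}_\delta)\big)\le A\delta^\gamma$$
*for all injective holomorphic maps $\phi:\mathbb D^n\to U$ and all $0<\delta<1/2$.*

The proof gives an exponent of the best possible order.

**Theorem B.** *If (iv) holds with $\alpha\le1$, then $u$ is Hölder continuous with exponent $c_n\alpha^n$, where $c_n>0$ depends only on $n$. Conversely, there is $C=C(X,\omega)$ such that for every small $\alpha$ some probability measure satisfies (iv) with this $\alpha$ and has no solution of class $C^{C\alpha^n}$.*

Under Hiep's hypothesis we find the exact threshold.

**Theorem C.** *Let $\mu$ satisfy (1.1) with $0<\alpha\le2$. Let $1<p\le\infty$, $1/p+1/q=1$, and $0\le f\in L^p(\mu)$ with $\int_Xf\,d\mu=1$. Then $\omega_u^n=f\mu$ has a solution which is Hölder continuous with every exponent $\beta<\min(1,\frac{\alpha}{nq})$. For all $X,\alpha,p$ and every $\beta\in(\frac{\alpha}{nq},1]$ there are such $\mu$ and $f$ with no solution of class $C^\beta$.*

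For example, the volume measure of a compact $C^1$ real hypersurface gives all exponents below $1/(nq)$. For $\mu=\omega^n$ the threshold $2/(nq)$ was recently obtained by Hu and Zhou [HZ] using the Kähler-Ricci flow, improving the $2/(nq+1)$ of [DDGHKZ]. They report that McCleerey has also announced it. Our proof is different. We do not decide the endpoint $\beta=\alpha/(nq)$.

**Corollary D.** *Let $(Y,\eta)$ be a compact Hermitian manifold of dimension $n$. A nonzero finite positive measure $\mu$ on $Y$ is moderate if and only if $(\eta+dd^cu)^n=c\mu$ for some $c>0$ and some Hölder continuous $\eta$-psh function $u$.*

Theorem A is proved in three steps.

1. Cutting a thin tube into short pieces of very small capacity gives (v). The balance between the number of pieces and their size is suggested by the method of Bombieri and Pila [BP].
2. A $\delta$-neighbourhood of an algebraic hypersurface of degree $d$ is covered by a number of tubes polynomial in $d$ and $\log(1/\delta)$. This is an elementary variant of the coverings in [CFY] and [BN].
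3. At each dyadic scale $r$, a psh function is replaced by polynomials whose degree is a small power of $1/r$, using Demailly's approximation [De1].

Section 3 builds on the use of the Kiselman-Legendre transform in [De2] and [DDGHKZ], and on the auxiliary equations of [Ko2] and [GLZ].

## 2. Preliminaries

We take $dd^c=\frac i\pi\partial\bar\partial$. Geodesic balls are written $B(x,r)$ and Euclidean balls $\mathbb B(z,r)$, with $\mathbb B_r=\mathbb B(0,r)$. The disc of radius $r$ is $\mathbb D_r$, and $\mathbb D=\mathbb D_1$. The mean value over $E$ with respect to volume is $\operatorname{avg}_E$. Constants $C$ may change from line to line, but never depend on the parameters $\delta,r,R,s$.

**2.1.** The capacity of [Ko2] is
$$C_X(K)=\sup\Big\{\int_K\omega_\varphi^n:\ \varphi\in\mathrm{PSH}(X,\omega),\ -1\le\varphi\le0\Big\}.$$
For compact $K$ put $T_X(K)=\exp(-\sup\{\sup_X\varphi:\varphi\in\mathrm{PSH}(X,\omega),\ \varphi\le0\text{ on }K\})$. By [GZ, Proposition 7.1],
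$$T_X(K)\le e\cdot\exp(-C_X(K)^{-1/n}).\tag{2.1}$$
The Bedford-Taylor capacity $\mathrm{Cap}(K,G)$ of [BT] is a biholomorphic invariant and decreases as $G$ grows. We have $\mathrm{Cap}(\prod_i\overline{\mathbb D}_{r_i},\mathbb D^n)=\prod_i(\log\frac1{r_i})^{-1}$.

**2.2.** A measure $\mu$ is *moderate* if, for every open set $U$, compact set $K\subset U$ and compact family of psh functions $\varphi$ on $U$, the integrals $\int_Ke^{-\epsilon\varphi}d\mu$ are uniformly bounded for some $\epsilon>0$. If $v$ is a Hölder continuous psh function, then $(dd^cv)^n$ is moderate [DNS, Corollary 1.2].

**2.3.** We write $\mu\in\mathcal M(\alpha,A)$ when the inequality in (iv) holds. Measures satisfying (1.1) belong to some class $\mathcal M(\alpha',A')$, by the proof of [H, Proposition 2.7].

A probability measure $\mu\in\mathcal M(\alpha,A)$ satisfies $\mu\le C(\alpha,A)\,C_X^2$. Hence $\mu=\omega_u^n$ for a continuous $\omega$-psh $u$ with $-C\le u\le0$, where $C$ depends only on $X,\omega,\alpha,A$ ([Ko1], [Ko2], [EGZ]). The solution is unique up to a constant [Di].

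By Hölder's inequality, $g\mu\in\mathcal M(\alpha/q,\|g\|_{L^p(\mu)}A^{1/q})$ for $g\ge0$. Apply this to $g+1-\int g\,d\mu$. It follows that, for fixed $p>1$ and every $g\ge0$ with $\|g\|_{L^p(\mu)}\le1$, there is a continuous $\omega$-psh function $\psi$ such that
$$\omega_\psi^n\ge g\mu,\qquad -C\le\psi\le0,\tag{2.2}$$
with $C$ independent of $g$.

**2.4.** For bounded $\omega$-psh functions $u,w$ and $0\le k\le n$, the partial comparison principle [Di, Theorem 2.3] gives
$$\int_{\{u<w\}}\omega_w^k\wedge\omega_u^{n-k}\le\int_{\{u<w\}}\omega_u^n.\tag{2.3}$$

**2.5.** Fix finitely many charts $U_j\simeq\mathbb B_{5\sqrt n}$, with coordinates extending past their closures, whose unit balls $\mathbb B_1^j$ cover $X$. The charts can be taken arbitrarily small. We arrange that $\omega=dd^cg_j$ on $U_j$, with $g_j$ smooth up to the boundary and $-1\le g_j\le0$. Fix $\Lambda\ge1$ such that, on each $\mathbb B_4^j$, the geodesic and Euclidean distances of nearby points agree up to the factor $\Lambda$.

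**2.6.** A *cell* in $U$ is an injective holomorphic map $\phi:\mathbb D^n\to U$. Its *core* is $\phi(\overline{\mathbb D}_{1/2}^{\,n})$. A *$\delta$-tube* in $U$ is a set $\phi(\{\zeta\in\overline{\mathbb D}_{1/2}^{\,n}:|\zeta_i|\le\delta\})$, where $\phi$ is a cell in $U$ and $1\le i\le n$. Thus (v) says that $\delta$-tubes in $U$ have mass at most $A\delta^\gamma$.

## 3. Stability estimates for the solutions

In this section $u$ is a continuous $\omega$-psh function, and constants may depend on $\|u\|_\infty$. Put
$$u_\delta(x)=\max_{\overline B(x,\delta)}u,\qquad\Omega(\delta)=\sup_X(u_\delta-u).$$
Thus $\Omega$ is the modulus of continuity of $u$, and $\Omega(k\delta)\le k\Omega(\delta)$ for integers $k\ge1$.

**3.1. Lemma.** *There is $C$ such that for $0<\delta\le s\le1/C$ one can find a continuous $\omega$-psh function $v$ with the following properties.*

*(a) $|v|\le C$ and $v\le u_\delta+Cs$.*

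*(b) If $v\le u+Hs$ on $X$ for some $H>0$, then $\Omega(e^{-H-C}\delta)\le(H+C)s$.*

*Proof.* Put
$$V=\inf_{0<t\le\delta}\Big(u_t+s\log\frac\delta t\Big),\qquad W_j(z)=\inf_{0<t\le\delta}\Big(\max_{\overline{\mathbb B}(z,t)}(g_j+u)+s\log\frac\delta t\Big)\quad(z\in\mathbb B_3^j).$$
Then $u\le V\le u_\delta$. Each $W_j$ is psh by Kiselman's minimum principle [Ki]. It is continuous, because the infimum may be restricted to a compact interval of $t$. Replacing $t$ by $t/\Lambda$ in either infimum gives
$$|W_j-g_j-V|\le s\log\Lambda+C\delta\le C_1s.$$

Choose smooth functions $0\le\chi_j\le1$, equal to $1$ on $\mathbb B_1^j$ and supported in $\mathbb B_2^j$. Set
$$v_0(x)=\max_{j:\,x\in\mathbb B_3^j}\big(W_j-g_j+3C_1s\chi_j\big)(x).$$
We have $v_0\ge V+2C_1s$, while the $j$-th term is at most $V+C_1s$ outside $\mathbb B_2^j$. So $v_0$ is continuous and $dd^cv_0\ge-(1+C_2s)\omega$. The function $v=v_0/(1+C_2s)$ is $\omega$-psh and satisfies $|v-V|\le Cs$. This gives (a).

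If $v\le u+Hs$, then for each $x$ there is $t\le\delta$ with
$$u_t(x)-u(x)+s\log(\delta/t)\le(H+C)s.$$
Both $u_t(x)-u(x)$ and the logarithm are non-negative. Hence $t\ge e^{-H-C}\delta$, and (b) follows. $\square$

Given $v$ as above and $\psi$ as in (2.2), we shall compare $u$ with $w=(1-2s)v+s\psi$. For $s\le1/2$ this function satisfies
$$\omega_w\ge s\omega+s\omega_\psi,\qquad|w-v|\le Cs,\qquad w\le u_\delta+Cs.\tag{3.1}$$

**3.2. Proposition.** *Suppose that $\mu=\omega_u^n\in\mathcal M(\alpha,A)$ and that $\int_X(u_\delta-u)\,d\mu\le C\delta^b$ for small $\delta$, where $0<b\le1$. Then $u$ is Hölder continuous with exponent $b/(2n+2)$.*

*Proof.* Let $s=\delta^{b/(2n+2)}$ and $E=\{u_\delta-u>s\}$. Then $\mu(E)\le Cs^{2n+1}$. So $g=2s^{-n}1_E$ has norm at most $1$ in $L^2(\mu)$ when $\delta$ is small. Take the corresponding $\psi$ and $w$. By (3.1), the open set $G=\{w-u>(C+1)s\}$ lies in $E$. By (2.3),
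$$2\mu(G)+s^n\int_G\omega^n\le\int_G\omega_w^n\le\mu(G).$$
Thus $G$ is empty, so $v\le u+Cs$. Lemma 3.1(b) completes the proof. $\square$

The rest of this section is needed only for Theorem C. We start with a trace inequality of a classical type.

**3.3. Lemma.** *Let $\mu$ satisfy (1.1) and let $0<\sigma<\alpha$. There are $k>2$ and $C$ such that, for small $R$,*
$$\|\varphi\|_{L^k(\mu)}^2\le CR^\sigma\int_X|\nabla\varphi|^2\omega^n$$
*whenever $\varphi\in W^{1,2}(X)$ is continuous, non-negative, and vanishes on at least half the volume of every ball of radius $R$.*

*Proof.* Normalize $\int_X|\nabla\varphi|^2\omega^n=1$ and put $I_r(x)^2=r^{2-2n}\int_{B(x,r)}|\nabla\varphi|^2\omega^n$. Poincaré's inequality gives $\operatorname{avg}_{B(x,R)}\varphi\le CI_R(x)$. It also bounds the difference of the means over $B(x,r)$ and $B(x,r/2)$ by $CI_r(x)$. Hence $\varphi\le C\sum_{i\ge0}I_{2^{-i}R}$ everywhere.

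Now $I_r\le r^{1-n}$, and $\int I_r^2\,d\mu\le Ar^\alpha$ by Fubini's theorem and (1.1). So $\int I_r^k\,d\mu\le Ar^{\alpha-(k-2)(n-1)}$. For $k$ close to $2$ this gives $\|I_r\|_{L^k(\mu)}\le Cr^{\sigma/2}$, and we sum over $i$. $\square$

**3.4. Proposition.** *Let $\mu$ be a probability measure satisfying (1.1). Suppose that $\omega_u^n=f\mu$ with $f\in L^p(\mu)$, $1<p<\infty$, and let $0<\beta<\min(1,\frac\alpha{nq})$. There are $C,\kappa,\theta_0,R_0>0$ such that*
$$\Omega(\kappa\delta)\le C\Big(\frac\delta R\,\Omega(R)+R^\beta\Big)\qquad\text{for }0<R\le R_0,\quad0<\delta\le\theta_0R.$$

*Proof.* Put $s=\frac\delta R\Omega(R)+R^\beta$. If $\theta_0$ and $R_0$ are small, then $s$ is small and $\delta\le s$. Choose $p'\in(1,p)$ and $\sigma<\alpha$ with $\beta np/(p-p')\le\sigma$. Let
$$M=C_0s^{-np'/(p-p')},\qquad C_0^{\,p-p'}=2^{p'}\|f\|_{L^p(\mu)}^p.$$
Then $g=2s^{-n}f1_{\{f>M\}}$ has norm at most $1$ in $L^{p'}(\mu)$. Since $s\ge R^\beta$, we also have
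$$Ms^{1-n}\le C_0sR^{-\sigma}.\tag{3.2}$$
Take the corresponding $\psi$ and $w$, and set $h=w-u$ and $E_t=\{h>t\}$. By Lemma 3.1(b) it suffices to prove $h\le Cs$.

*Step 1: an energy inequality.* By (2.3) with $k=n$ and (3.1),
$$2\int_{E_t\cap\{f>M\}}f\,d\mu\le\int_{E_t}f\,d\mu.$$
Hence $\int_{E_t}f\,d\mu\le2M\mu(E_t)$. Now (2.3) with $k=n-1$ gives
$$s^{n-1}\int_{E_t}\omega_u\wedge\omega^{n-1}\le2M\mu(E_t)\qquad(t\in\mathbb R).$$
The function $\varphi=(h-t)_+$ is continuous and lies in $W^{1,2}$. Integrating by parts, and then integrating the last inequality over the levels above $t$, we get
$$\int_Xd\varphi\wedge d^c\varphi\wedge\omega^{n-1}=\int_X\varphi\,(\omega_u-\omega_w)\wedge\omega^{n-1}\le2Ms^{1-n}\int_X\varphi\,d\mu.\tag{3.3}$$

*Step 2: a density estimate.* We claim that $\operatorname{avg}_{B(x,R)}(u_\delta-u)\le Cs$ for all $x$. Take $j$ with $x\in\mathbb B_1^j$, and put $F=g_j+u$ and $\rho=\Lambda\delta$. The sub-mean value inequality gives
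$$\sup_{\mathbb B(y,\rho)}F-F(y)\le4^n\operatorname{avg}_{\xi\in\mathbb B_{2\rho}}|F(y+\xi)-F(y)|.$$
The mean of the right side over $y\in\mathbb B(x,\Lambda R)$ is at most
$$C\rho\operatorname{avg}_{\mathbb B(x,3\Lambda R)}|\nabla F|\le C\frac\delta R\operatorname{osc}_{\mathbb B(x,4\Lambda R)}F\le C\frac\delta R\big(\Omega(R)+R\big).$$
Here we used Caccioppoli's inequality for bounded subharmonic functions. Since $g_j$ is Lipschitz, the claim follows. By (3.1) and Chebyshev's inequality, there is $t_0=Cs$ such that $E_{t_0}$ fills at most half of each ball of radius $R$.

*Step 3: iteration.* For $t\ge t_0$, Lemma 3.3, (3.3) and (3.2) give
$$\|\varphi\|_{L^k(\mu)}^2\le C_1s\int_X\varphi\,d\mu\le C_1s\,\|\varphi\|_{L^k(\mu)}\,\mu(E_t)^{1-1/k}.$$
Therefore $\mu(E_{t+\tau})\le(C_1s/\tau)^k\mu(E_t)^{k-1}$ for all $\tau>0$. As $k>2$, Stampacchia's lemma [KS, Chapter II, Lemma B.1] yields $\mu(E_{t_1})=0$ for $t_1=t_0+2^{(k-1)/(k-2)}C_1s$. By (3.3), the function $(h-t_1)_+$ is constant. It vanishes somewhere, so $h\le t_1\le Cs$. $\square$

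## 4. Local estimates in pluripotential theory

**4.1. Proposition.** *Let $\mu\in\mathcal M(\alpha,A)$ with $\alpha\le1$, and put $\gamma=(\frac\alpha{4n-2})^n$. For $0<\delta<1/2$, every $\delta$-tube in a chart $U_j$ has mass at most $C_nA\delta^\gamma$.*

*Proof.* If $\varphi$ is $\omega$-psh with $-1\le\varphi\le0$, then $(g_j+\varphi)/2$ is psh with values in $[-1,0]$. Hence $C_X(K)\le2^n\mathrm{Cap}(K,G)$ whenever $K\subset G\subset U_j$ with $G$ open.

Let the tube be $\phi(\overline{\mathbb D}_{1/2}^{\,n-1}\times\overline{\mathbb D}_\delta)$ and put $r=\delta^\gamma$. The tube is covered by $C_nr^{2-2n}$ sets
$$K_a=\phi\big((a+\overline{\mathbb D}_{r/2}^{\,n-1})\times\overline{\mathbb D}_\delta\big),\qquad a\in\overline{\mathbb D}_{1/2}^{\,n-1}.$$
By 2.1, the capacity of $K_a$ in $\phi((a+\mathbb D_{1/2}^{n-1})\times\mathbb D)$ is $\gamma^{1-n}(\log\frac1\delta)^{-n}$. Thus
$$\alpha\,C_X(K_a)^{-1/n}\ge\frac\alpha2\,\gamma^{1-1/n}\log\frac1\delta=(2n-1)\log\frac1r.$$
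So $\mu(K_a)\le Ar^{2n-1}$, and the tube has mass at most $C_nAr$. $\square$

Write $z=(z',z_n)$. For a polynomial $P$ put
$$Z_\delta(P)=\{z\in\mathbb C^n:\ P(z',t)=0\text{ for some }t\text{ with }|t-z_n|\le\delta\}.$$

**4.2. Proposition.** *Let $P\not\equiv0$ be a polynomial on $\mathbb C^n$ of degree at most $d$, where $d\ge1$. Let $0<\delta\le1/4$ and $L=\log\frac1\delta$. Then $\overline{\mathbb D}^n$ is covered by at most $C_nd^{2^n-1}L^{n^2}$ sets. Each of them is either a $\delta$-tube in $\mathbb D_4^n$, or the core of a cell $\phi$ in $\mathbb D_4^n$ such that $P\circ\phi$ has no zeros on $\mathbb D^n$. The tubes alone cover $\overline{\mathbb D}^n\cap Z_\delta(P)$.*

*Proof.* We use induction on $n$. For $n=0$ the space is a point and one cell suffices.

Let $n\ge1$. Replace $P$ by the product of the distinct irreducible factors of $z_n(z_n-1)P$. This only enlarges the zero set. Let $Q(z')$ be the product of the leading coefficient of $P$ in $z_n$ and the resultant of $P$ and $\partial P/\partial z_n$. By Gauss's lemma $Q\not\equiv0$, and $\deg Q\le2(d+2)^2$. Apply the induction hypothesis to $Q$.

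If $T$ is one of the resulting tubes, coming from a cell $\psi$, then $T\times\overline{\mathbb D}$ is a $\delta$-tube for the cell $(\psi(\zeta'),2\zeta_n)$. It remains to cover the part of $\overline{\mathbb D}^n$ lying over the core of a cell $\psi$ with $Q\circ\psi$ zero-free.

The roots of $P(\psi(\xi),\cdot)$ are holomorphic functions $y_1,\dots,y_k$ of $\xi\in\mathbb D^{n-1}$, with $k\le d+2$. They are pairwise distinct at every point. Two of them are the constants $0$ and $1$, so the others omit these two values.

Let $\eta=c/L$, where $c\le1/80$ is an absolute constant fixed below. Cover $\overline{\mathbb D}_{1/2}^{\,n-1}$ by $C_nL^{2n-2}$ polydiscs $D=a+\overline{\mathbb D}_\eta^{\,n-1}$ with centres in $\overline{\mathbb D}_{1/2}^{\,n-1}$. Fix one of them and put $D^*=a+\mathbb D_{2\eta}^{n-1}$. Call a root *near* if its modulus is at most $4$ at some point of $D^*$.

*Step 1: near roots move almost in parallel.* We claim that every difference $g$ of two near roots satisfies
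$$|g(\xi')-g(\xi)|\le\tfrac18\big(|g(\xi)|+\delta\big)\qquad(\xi,\xi'\in D^*).\tag{4.1}$$

Suppose that $|y_i(\xi_0)|\le4$ with $\xi_0\in D^*$. Apply Schottky's theorem on the complex lines through $\xi_0$ in $\xi_0+\mathbb D_{2/5}^{n-1}$. It gives $|y_i|\le S$ on $\xi_0+\mathbb D_{1/5}^{n-1}$, with $S\ge1$ an absolute constant. Hence $|g|\le2S$ on $\xi_1+\mathbb D_{1/10}^{n-1}$ for every $\xi_1\in D^*$.

If $|g|<\delta/16$ on $D^*$, then (4.1) is clear. Otherwise take $\xi_1\in D^*$ with $|g(\xi_1)|\ge\delta/16$. Since $g$ has no zeros, we can write $g=2Se^{-F}$ on $\xi_1+\mathbb D_{1/10}^{n-1}$, where $\operatorname{Re}F\ge0$ and $\operatorname{Re}F(\xi_1)\le\log(32S/\delta)$. Carathéodory's inequality on lines through $\xi_1$ gives
$$|F-F(\xi_1)|\le160\,\eta\log(32S/\delta)\quad\text{on }D^*.$$
Fix $c$ so that the right side is at most $1/20$ for all $\delta\le1/4$. Then $|g(\xi')/g(\xi)-1|\le e^{1/10}-1<1/8$, which proves (4.1).

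*Step 2: the covering.* Choose a set $\mathcal N$ of at most $CL$ points in the annulus $\{\delta\le|b|\le1\}$, such that every $b$ in the annulus satisfies $|b-\nu|\le|\nu|/10$ for some $\nu\in\mathcal N$.

Let $(\xi,t)\in D\times\overline{\mathbb D}$, and let $y_i(\xi)$ be a root closest to $t$. Put $b=t-y_i(\xi)$ and $\lambda=|b|$. Since $0$ is a root, $\lambda\le1$ and $|y_i(\xi)|\le2$. So $y_i$ is near, and (4.1) applied to $y_i-0$ gives $|y_i|<5/2$ on $D^*$.

If $\lambda\le\delta$, then $(\psi(\xi),t)$ lies in the $\delta$-tube $\{|\zeta_n|\le\delta\}$ of the cell
$$\zeta\mapsto\big(\psi(\xi'),\ y_i(\xi')+\zeta_n\big),\qquad\xi'=a+2\eta\zeta'.$$
This is always the case when $(\psi(\xi),t)\in Z_\delta(P)$.

If $\lambda>\delta$, take $\nu\in\mathcal N$ with $|b-\nu|\le|\nu|/10$. Then $(\psi(\xi),t)$ lies in the core of the cell
$$\zeta\mapsto\big(\psi(\xi'),\ y_i(\xi')+\nu+\tfrac15|\nu|\zeta_n\big),\qquad\xi'=a+2\eta\zeta'.$$
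We check that $P$ has no zero on the image of this cell. A point $(\psi(\xi'),t')$ of the image satisfies
$$|t'|<4,\qquad|t'-y_i(\xi')-b|\le\tfrac3{10}|\nu|\le\tfrac13\lambda.$$
By the first inequality, $t'$ is not the value of a root which is not near. Let $y_l$ be a near root and put $g=y_l-y_i$. Then $|g(\xi)-b|=|y_l(\xi)-t|\ge\lambda$. By (4.1),
$$|g(\xi')-b|\ge|g(\xi)-b|-\tfrac18\big(|g(\xi)-b|+\lambda+\delta\big)\ge\tfrac58\lambda.$$
Hence $t'\ne y_l(\xi')$, as required.

All these cells take values in $\mathbb D_4^n$ and are determined by $\psi,a,i,\nu$. So each $\psi$ produces at most $C_ndL^{2n-1}$ sets. The total number is at most
$$C_n\,dL^{2n-1}\cdot(d^2)^{2^{n-1}-1}L^{(n-1)^2}=C_nd^{2^n-1}L^{n^2}.\qquad\square$$

For a function $w$ on a domain in $\mathbb C^n$ put $\tilde w_r(z)=\operatorname{avg}_{\mathbb B(z,r)}w$.

**4.3. Theorem.** *Let $\mu$ be a positive measure of mass at most $1$ on $\mathbb B_{5\sqrt n}$. Suppose that all $\delta$-tubes in this ball, $0<\delta<1/2$, have mass at most $A\delta^\gamma$, where $0<\gamma\le1$. Put $b=\gamma/2^{n+1}$. Then*
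$$\int_{\mathbb B_1}(\tilde w_r-w)\,d\mu\le C(n,\gamma,A)\,(\operatorname{osc}w)\,r^b$$
*for all bounded psh functions $w$ on $\mathbb B_5$ and all $0<r\le1/4$.*

*Proof.* We may assume $-1\le w\le0$. Put $L=\log\frac1r$. In this proof constants depend only on $n,\gamma,A$.

*Step 1: polynomials.* Let $P\not\equiv0$ have degree at most $d$, and put $F=\log|P|$. Then
$$\tilde F_r(z)-\tilde F_{r/2}(z)=\operatorname{avg}_{h\in\mathbb B_r}\frac1{2\pi}\int_0^{2\pi}\big[F(z+e^{i\theta}h)-F(z+\tfrac12e^{i\theta}h)\big]\,d\theta.$$
For almost every $h$, the polynomial $t\mapsto P(z+th)$ is not identically zero. By Jensen's formula the circle mean above then lies in $[0,d\log2]$. It vanishes unless $P$ has a zero on the disc $z+\overline{\mathbb D}h$.

Fix $h\ne0$ and choose unitary coordinates in which $h$ lies on the last axis. The points $z\in\mathbb B_1$ for which this disc contains a zero lie in $\overline{\mathbb D}^n\cap Z_r(P)$. By Proposition 4.2, they form a set of mass at most $Cd^{2^n-1}L^{n^2}r^\gamma$. Fubini's theorem gives
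$$\int_{\mathbb B_1}(\tilde F_r-\tilde F_{r/2})\,d\mu\le Cd^{2^n}L^{n^2}r^\gamma.\tag{4.2}$$

*Step 2: approximation of $w$.* Let $m\ge1$ be an integer and put $d=2m+d_0$, with $d_0=d_0(n)$ fixed below. Let $\sigma_1,\dots,\sigma_N$ be an orthonormal basis of the polynomials of degree at most $d$, for the norm
$$\|P\|^2=\int_{\mathbb B_2}|P|^2e^{-2mw}\,dV.$$
Here $N\le(d+1)^n$. Put
$$W=\frac1{2m}\log\sum_i|\sigma_i|^2=\frac1m\log\sup_{\|P\|\le1}|P|.$$

Fix $z\in\mathbb B_2$. The Ohsawa-Takegoshi theorem [OT] gives a holomorphic function $G$ on $\mathbb B_5$ with
$$G(z)=e^{mw(z)},\qquad\int_{\mathbb B_5}|G|^2e^{-2mw}\,dV\le C_n.$$
Since $w\le0$, we have $|G|\le C_n$ on $\mathbb B_4$. So the Taylor polynomial $P$ of $G$ of degree $d$ satisfies, on $\mathbb B_2$,
$$|G-P|\le C_n2^{-d}\le\tfrac12e^{-m}\le\tfrac12e^{mw},$$
provided $d_0$ is large enough. Thus $|P(z)|\ge\frac12e^{mw(z)}$ and $\|P\|\le C_n$. Hence $W\ge w-C/m$ on $\mathbb B_2$.

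On the other hand, $\int_{\mathbb B_2}e^{2m(W-w)}dV=N$. The concavity of the logarithm now gives, everywhere on $\mathbb B_1$ and for $0<t\le1$,
$$-\frac Cm\le\tilde W_t-\tilde w_t\le\frac1{2m}\log(CNt^{-2n}).\tag{4.3}$$

Let $\lambda$ be the invariant probability measure on the unit sphere of $\mathbb C^N$. By unitary invariance,
$$W=\frac1m\int\log\Big|\sum_ia_i\sigma_i\Big|\,d\lambda(a)+\text{constant}.$$
Apply (4.2) to each polynomial $\sum_i a_i\sigma_i$ and integrate in $a$. Together with (4.3), this gives
$$\int_{\mathbb B_1}(\tilde w_r-\tilde w_{r/2})\,d\mu\le C\,\frac{\log(m/r)}m+Cm^{2^n-1}L^{n^2}r^\gamma.$$

*Step 3: summation.* Choose $m=\lceil r^{-\gamma/2^n}\rceil$. The right side is then at most $CL^{n^2}r^{\gamma/2^n}\le Cr^b$. Apply this at the radii $2^{-i}r$, $i\ge0$, and add. Since $\tilde w_t$ decreases to $w$ at every point as $t\to0$, the theorem follows by monotone convergence. $\square$

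## 5. Main results

*Proof of Theorem A.* The implication (i)$\Rightarrow$(ii) is the theorem of [DNS]. For (ii)$\Rightarrow$(iii), apply 2.2 to $g_j+\varphi$ in each chart.

(iii)$\Rightarrow$(iv). We first show that there are $\alpha,A>0$ with $\int e^{-\alpha\varphi}d\mu\le A$ for all $\omega$-psh $\varphi$ with $\sup_X\varphi=0$. Otherwise there are such functions $\varphi_k$ with $\int e^{-4^{-k}\varphi_k}d\mu\ge k$. The function $\varphi=\sum_{k\ge1}2^{-k}\varphi_k$ is $\omega$-psh. For every $\epsilon>0$ we have $\epsilon\varphi\le4^{-k}\varphi_k$ for large $k$, which contradicts (iii).

Now let $K$ be compact, and let $\varphi$ be $\omega$-psh with $\varphi\le0$ on $K$. The uniform bound gives $\mu(K)\le Ae^{-\alpha\sup_X\varphi}$. So $\mu(K)\le AT_X(K)^\alpha$. Then (iv) follows from (2.1) and inner regularity.

(iv)$\Rightarrow$(v). We may assume $\alpha\le1$ and apply Proposition 4.1.

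(v)$\Rightarrow$(iii). Take the charts so small that Theorem 4.3 applies in each. Let $\varphi$ be $\omega$-psh with $\varphi\le0$. By Skoda's theorem, $e^{-a\varphi}$ is integrable with respect to volume for some $a>0$. Jensen's inequality then gives $\tilde\varphi_r\ge-C_1\log\frac1r$ on $\mathbb B_1^j$ for $r\le1/4$.

For large $t$ put $r=e^{-t/(2C_1)}$ and $w=g_j+\max(\varphi,-t)$. Then $\operatorname{osc}w\le t+1$, and $\tilde w_r-w\ge t/2-1$ on $\mathbb B_1^j\cap\{\varphi\le-t\}$. Theorem 4.3 yields
$$\mu(\mathbb B_1^j\cap\{\varphi\le-t\})\le Ce^{-bt/(2C_1)},$$
which proves (iii).

(iv)$\Rightarrow$(i). Assume $\alpha\le1$, and let $u$ be the continuous solution given by 2.3. By Proposition 4.1, Theorem 4.3 applies to $w=g_j+u$ in each chart, with
$$b=2^{-n-1}\Big(\frac\alpha{4n-2}\Big)^n.$$
The function $\tilde w_r$ dominates $w$ and is Lipschitz with constant $C/r$. So on $\mathbb B_1^j$, for small $\delta$ and $r=\sqrt\delta$,
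$$u_\delta-u\le\tilde w_r-w+C\delta/r.$$
Hence $\int_X(u_\delta-u)\,d\mu\le C\delta^{b/2}$. By Proposition 3.2, $u$ is Hölder continuous with exponent $b/(4n+4)$. $\square$

*Proof of Theorem C.* We may assume that $p<\infty$ and, after rescaling $f$, that $\mu(X)=1$. By 2.3 there is a continuous solution $u$. Proposition 3.4 with $\kappa\delta=\theta R$ gives
$$\Omega(\theta R)\le C\kappa^{-1}\theta\,\Omega(R)+CR^\beta\qquad(\theta\le\kappa\theta_0,\ R\le R_0).$$
Since $\beta<1$, we can fix $\theta<1$ with $\theta\le\kappa\theta_0$ and $C\kappa^{-1}\theta\le\theta^\beta/2$. The numbers $a_i=\Omega(\theta^iR_0)/(\theta^iR_0)^\beta$ then satisfy $a_{i+1}\le a_i/2+C\theta^{-\beta}$. They are therefore bounded, so $u\in C^\beta$.

For sharpness we use a variant, with an isolated singularity, of the examples in [P] and [GKZ]. Let $1<p\le\infty$ and $\frac\alpha{nq}<\beta\le1$. Fix coordinates $z=(z_1,z'')$ identifying an open subset of $X$ with a neighbourhood of $\overline{\mathbb D}^n$. The measure
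$$\mu_\alpha=\omega^n+1_{\mathbb D_{1/2}^n}|z_1|^{\alpha-2}\,dV$$
satisfies (1.1). Choose $a$ with $\frac\alpha{nq}<2a<\beta$, and then an integer $N$ so large that
$$\ell:=2an-\alpha-\frac{2(n-1)}N>-\frac\alpha p.$$
Put $\rho=|z_1|^2+|z''|^{2N}$. Since $\log\rho$ is psh, $\rho^a$ is psh. It is bounded near $0$, so its Monge-Ampère measure has no atom there. As $a<1$,
$$(dd^c\rho^a)^n\le(a\rho^{a-1}dd^c\rho)^n\le C\rho^{\,an-1-(n-1)/N}\,dV.$$

Take a potential $g$ of $\omega$ near $0$ that is comparable to $|z|^2$. Let $\chi$ be the regularized maximum of $g$ and a small positive constant, minus $g$. Then $\chi$ extends by zero to a smooth $\omega$-psh function supported near $0$, and $\omega_\chi=0$ in a neighbourhood of $0$. Let $\vartheta$ be a cutoff function in the chart, equal to $1$ near the support of $\chi$.

For small $\epsilon$, the function $u=\chi+\epsilon\vartheta\rho^a$ is $\omega$-psh and smooth away from $0$. Near $0$ we have $\omega_u^n=\epsilon^n(dd^c\rho^a)^n$. Thus $\omega_u^n=f\mu_\alpha$, where $f$ is bounded away from $0$ and
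$$f\le C\rho^{\ell/2}\le C(1+|z_1|^\ell)\quad\text{near }0.$$
For $p<\infty$ we have $p\ell+\alpha>0$, so $f\in L^p(\mu_\alpha)$. For $p=\infty$ we have $\ell>0$, so $f$ is bounded. Near $0$, $u(z_1,0)$ is $\epsilon|z_1|^{2a}$ plus a smooth function. Hence $u\notin C^\beta$, and by uniqueness no solution is of class $C^\beta$. $\square$

*Proof of Theorem B.* The proof of (iv)$\Rightarrow$(i) gives the first assertion, with
$$c_n^{-1}=2^{n+3}(n+1)(4n-2)^n.$$

For the second, let $m\ge3$ be an integer. The example above, with $p=\infty$ and $2/m$ in place of $\alpha$, gives a probability measure $\omega_u^n\le C_m\mu_{2/m}$ with $u\notin C^{3/m}$. We show that $\mu_{2/m}\in\mathcal M(cm^{-1/n},A_m)$ with $c>0$ independent of $m$.

We use two standard facts.

- For compact $E\subset\mathbb D^n$, the volume satisfies $V(E)\le C\exp(-c\,\mathrm{Cap}(E,\mathbb B_{2\sqrt n})^{-1/n})$ ([Ko1], [Ze]).
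- For compact $K\subset\overline{\mathbb D}_{1/2}^{\,n}$, we have $\mathrm{Cap}(K,\mathbb D^n)\le C\,C_X(K)$ ([Ko2]).

Let $\pi(z)=(z_1^m,z'')$. The relative extremal function of $\pi^{-1}(K)$ in $\mathbb D^n$ is the pull-back of that of $K$. Hence
$$\mathrm{Cap}(\pi^{-1}(K),\mathbb B_{2\sqrt n})\le\mathrm{Cap}(\pi^{-1}(K),\mathbb D^n)=m\,\mathrm{Cap}(K,\mathbb D^n).$$
Therefore
$$\int_K|z_1|^{2/m-2}dV=m\,V(\pi^{-1}(K))\le Cm\exp\big(-c\,m^{-1/n}C_X(K)^{-1/n}\big).$$
The measure $\omega^n$ also satisfies such a bound, by 2.3, so the claim follows. Given a small $\alpha$, take $m=\lfloor(c/\alpha)^n\rfloor$. Then $\omega_u^n$ satisfies (iv) with this $\alpha$, and $3/m\le C\alpha^n$. $\square$

*Proof of Corollary D.* By [KN], the equation has a Hölder continuous solution for some $c>0$ if and only if $\mu$ is locally dominated by Monge-Ampère measures of Hölder continuous psh functions. Such a measure is moderate by 2.2.

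Conversely, let $\mu$ be moderate. Restrict it to a relatively compact ball in a chart, and regard the restriction as a measure on $\mathbb C^n\subset\mathbb P^n$. If it is nonzero, then after normalization it satisfies (iii) on $\mathbb P^n$. Theorem A provides the required Hölder continuous local potential. $\square$
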